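# Gray Codes That Read O(1) Bits on Average and About Half the Bits in the Worst Case

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how many bits must be read to step through all $2^d$ bit strings of length $d$ when the current string is the only memory. We construct a cyclic Gray code in which a step writes one bit, reads at most $35/8+o(1)$ bits on average, and reads at most $d/2+O(d^{1/3})$ bits in the worst case. The best previously published bounds for Gray codes were $O(\log d)$ and $d$. Our average is within a factor $3/2$ of optimal, and our worst case is optimal up to the lower-order term. When $c$ bits may be written, we show that the optimal average is $2+\Theta(2^{-c})$ for large $d$.

## 1 Introduction

### 1.1 Problem Statement

A generating algorithm holds a string of $d$ bits. In each step it reads some of these bits and changes a few of them to obtain the next string. The resulting sequence is a *Gray code* if every step changes one bit, and a *quasi-Gray code* if every step changes a bounded number.

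Jansens [9] measures such an algorithm by its worst-case reads, worst-case writes, average reads, and the fraction of all strings that it generates, and obtains trade-offs between them. We show that one code can be optimal, or asymptotically optimal, in all four measures at once.

### 1.2 Definitions

We write $Q_d=\{0,1\}^d$. A *counter* of dimension $d$ is a generating algorithm whose successor map is a single cycle through $Q_d$. Thus all our counters are cyclic and space-optimal. A *Gray counter* writes one bit per step. Averages are taken over all $2^d$ steps. Logarithms have base 2, and $\log^{(i)}$ is the $i$-fold iterated logarithm.

### 1.3 Results Summary

The following table compares counters of dimension $d$. The number $c$ is a constant.

| Average read | Worst-case read | Worst-case write | Reference |
|---|---|---|---|
| $2-2^{1-d}$ | $d$ | $d$ | binary counting |
| $d$ | $d$ | $1$ | [8] |
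| $6\log d$ | $d$ | $1$ | [3, 9] |
| $6\log^{(2c-1)}d+11$ | $d$ | $c$ | [3, 9] |
| $17$ | $d$ | $O(\log^* d)$ | [3, 9] |
| – | $d-1$ | $3$ | [4] |
| $35/8$ | $d$ | $1$ | Theorem 4.3 |
| $35/8+o(1)$ | $d/2+O(d^{1/3})$ | $1$ | Theorem 4.8 |
| $2+2^{2-c}+o(1)$ | $d/2+O(d^{1/3})$ | $c\ge2$ | Corollary 4.9 |

Our main result is Theorem 4.8. In the other direction, Theorem 3.3 shows that the average is at least $3$ with one write and at least $2+2^{1-c}-o(1)$ with $c$ writes. Raskin [13] proved that the worst case is always at least $\lfloor d/2\rfloor$.

### 1.4 Organization

Section 2 reviews earlier work. Section 3 describes the model, gives two tools for assembling counters, and proves the lower bound. Section 4 contains the constructions, first for the average case and then for the worst case. Section 5 lists what remains open.

## 2 Previous work

### 2.1 Gray codes

The Binary Reflected Gray Code (BRGC) [8] needs the parity of the string at each step, so it reads all $d$ bits. Keeping that parity in an extra bit makes the average constant [10], but costs a second write and half of the states.

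Jansens [9] and Bose et al. [3] reach an average of $O(\log d)$ with no extra bit. Amarilli et al. [1] generate a Gray code with constant delay on a tape machine, whose state and head position are stored outside the $d$ bits.

### 2.2 Quasi-Gray codes

The composite codes of [3, 9] lower the average by advancing an expensive code only rarely, at the price of one more write. Our Lemma 4.2 follows that idea without the extra write.

Rahman and Munro [12] generate half of all strings with $\log d+O(1)$ reads and four writes. Chakraborty, Das, Koucký and Saurabh [5] generate at least $2^d-20d$ strings with $\log d+6$ reads and two writes. We borrow two of their ideas. One is to use a small counter as a clock for a list of simple operations. The other is to obtain a long cycle from a linear map.

### 2.3 Upper and lower bounds

Fredman [7] conjectured that every Gray counter reads all $d$ bits in the worst case. With three writes, Brodal, Greve, Pandey and Satti [4] achieve $d-1$ reads. Raskin [13] derived his lower bound from the fact that a cycle of length $2^d$ is an odd permutation. He conjectured that $d-o(d)$ reads are necessary for any number of writes. Theorem 4.8 shows that both conjectures are false.

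## 3 Decision Assignment Trees

### 3.1 The model

A Decision Assignment Tree (DAT) [7] is a binary tree whose internal nodes read bits and whose leaves assign values to bits. We assume that no path reads a bit twice. The worst-case number of reads is the height of the tree. If the DAT computes a permutation, then a leaf can only write bits read on its path, since otherwise two strings would have the same successor.

### 3.2 Assembling DATs

A *move* on $Q_N$ is a permutation $\pi$ that changes at most one bit of each string, together with a colouring of the non-fixed strings by $0$ and $1$ in which $x$ and $\pi(x)$ have different colours. The move has *height* at most $h$ if a decision tree of height $h$ determines whether $x$ is fixed and, if it is not, determines its colour and finds and reads the bit that changes.

A *gate* flips one bit provided that some other specified bits have specified values. Coloured by the value of the flipped bit, it is a move whose height is the number of bits involved.

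**Lemma 3.1.** *Suppose that a composition of at most $2^l$ moves of height at most $h$ is a single cycle on $Q_N$, where $l\ge1$. Then there is a Gray counter of dimension $N+l+3$ and height at most $h+l+3$ that has a leaf at depth $l+3$.*

*Proof.* Pad the list with identity moves to get $\pi_1,\dots,\pi_{2^l}$. A state is $(j,g,x)$, where $j$ is stored as an $l$-bit BRGC, $g\in Q_3$ and $x\in Q_N$.

For odd $j$, we go from $(j,000,x)$ to $(j,001,\pi_j(x))$ by giving $g$ the values below. At the bar, $g$ stays unchanged and $x$ is replaced by $\pi_j(x)$.

$$
\begin{array}{ll}
x\text{ fixed:} & 000,\ 100,\ 110,\ 010,\ 011,\ 111,\ 101,\ 001\\
x\text{ of colour }0: & 000,\ 100\ \mid\ 100,\ 101,\ 111,\ 011,\ 001\\
x\text{ of colour }1: & 000,\ 010,\ 110\ \mid\ 110,\ 010,\ 011,\ 111,\ 101,\ 001
\end{array}
$$

A string of colour $0$ occurs before the bar in the second line and after the bar in the third, so it meets each value of $g$ exactly once. A string of colour $1$ occurs in the two other segments, and also meets each value once. Hence these paths partition $\{j\}\times Q_3\times Q_N$. The next state is determined by $j$, $g$, and the output of the tree for $\pi_j$ on the current $x$.

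For even $j$ we do the same with the last bit of $g$ complemented, so the paths run from $001$ to $000$. At the end of each path we advance $j$ cyclically, reading only $j$ and $g$.

This defines a permutation that changes one bit per step. A full round of $j$ applies the given composition to $x$, so the permutation is a single cycle. ∎

The next lemma shows that one odd move is enough. Its 3-cycles come from the commutator trick of [2, 6].

**Lemma 3.2.** *Let $n\ge3$ and $N=K+n$. Let $\pi$ be a move of height at most $h$ on $Q_K\times Q_n$ that is an odd permutation and never changes the last $n$ bits. Then some composition of $O(2^KN^2)$ moves of height at most $\max(h,N/2+2)$ is a single cycle on $Q_N$.*

*Proof.* By Gaussian elimination, every invertible affine map of $\mathbb F_2^N$ is a composition of $O(N^2)$ gates of height at most 2. These gates are even permutations.

Choose two bits $u,v$ and split the others into nearly equal halves $U,V$. Let $\sigma$ flip $u$ when $v=1$ and $U=0$. Let $\tau$ flip $v$ when $u=1$ and $V=0$. Then $(\sigma\tau)^2$ is a 3-cycle on the three nonzero strings with $U=V=0$, and it fixes everything else. Any three distinct points of $\mathbb F_2^N$ are affinely independent, so every 3-cycle is conjugate to this one by an affine map. Thus every 3-cycle is a composition of $O(N^2)$ gates of height at most $N/2+2$.

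Identify $Q_n$ with the field of order $2^n$, and let $\mu$ multiply the last $n$ bits by a primitive element. This map is linear, so $\mu\pi$ is odd. As $2^N$ is even, $\mu\pi$ has an odd number of cycles. Each cycle contains a state whose field element is $0$ or $1$, so there are at most $2^{K+1}$ cycles.

Composing with a 3-cycle on points of three different cycles joins those cycles into one. At most $2^K$ such compositions leave a single cycle. ∎

### 3.3 A lower bound on the average

**Theorem 3.3.** *A Gray counter of dimension $d\ge3$ reads at least 3 bits in every step. A counter of dimension $d\ge c+2$ that writes at most $c$ bits reads at least $2+2^{1-c}-2/d$ bits on average.*

*Proof.* Suppose a Gray counter has a leaf of depth at most 2. Then some two bits divide $Q_d$ into quadrants so that all strings of one quadrant move to the same neighbouring quadrant $P$. Every string of $P$ now has its predecessor, so no step stays inside $P$. No step goes back, as that would close a 2-cycle. Hence all of $P$ moves on to the next quadrant. Repeating the argument gives cycles of length 4, a contradiction.

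For $c\ge2$ we use induction on $c$. The average equals the sum of $2^{-\mathrm{depth}}$ over the internal nodes. Every bit is read somewhere, so the height $h$ satisfies $2^h>d$. If both children of the root are internal, the average is at least
$$1+1+\sum_{i=2}^{h-1}2^{-i}\ \ge\ \frac52-\frac2d .$$

Otherwise the root reads a bit $t$, and one child, say for $t=0$, is a leaf. This leaf flips $t$ alone. Every string with $t=1$ then has its predecessor, so every step from such a string also flips $t$. The other subtree, without its write to $t$, is therefore a counter of dimension $d-1$ that writes at most $c-1$ bits. The average is at least
$$1+\frac12\Big(2+2^{2-c}-\frac2{d-1}\Big)\ \ge\ 2+2^{1-c}-\frac2d. \qquad ∎$$

## 4 Efficient generation of Gray codes

### 4.1 Reading a constant average number of bits

We first build a cheap cycle with two places at which other bits can be changed without a second write.

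A *tour* of $Q_r$ is a cyclic sequence that contains every string once, in which two terms are pairs of strings and the others are single strings. Strings in consecutive terms must differ in one bit. A pair $\{p_0,p_1\}$, together with the string $p$ before it and the string $q$ after it, is a *diamond*. We require the two diamonds to be disjoint, and call their six strings $p,p_0,p_1$ *open*.

A *tree for the tour* reads all $r$ bits of an open string. On any other string it finds and reads the bit that changes next.

Let $\pi$ be a move without fixed points on further bits $y$. To *run $\pi$ in a diamond*, we use the paths
$$(p,y),\ (p_\chi,y),\ (p_\chi,\pi(y)),\ (q,\pi(y)),$$
where $\chi$ is the colour of $y$. Since $\pi$ exchanges the two colour classes, these paths cover every state of the diamond exactly once.

**Lemma 4.1.** *For every $r\ge4$ there is a tour of $Q_r$ with a tree that reads $35/8-12\cdot2^{-r}$ bits on average.*

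*Proof.* For $r=4$ take
$$
\begin{array}{l}
0100,\ 0110,\ 0010,\ 0011,\ 0001,\ 0101,\ \{0111,1101\},\\
1111,\ 1110,\ 1010,\ 1011,\ 1001,\ 1000,\ \{0000,1100\}.
\end{array}
$$
Read the last three bits. If they are $110$, $010$ or $011$, the bit to change is known. Otherwise read the first bit too. The average is $3+5/8=35/8-12/16$.

To pass from $r$ to $r+1$, add a bit $y$ and run the move that flips $y$ in the first diamond. All other steps keep $y$. Two trips around the old tour now form a tour of $Q_{r+1}$, whose diamonds are the two copies of the old second diamond. The bit $y$ is read only at the six old open strings, which adds $6\cdot2^{-r}$ to the average. ∎

**Lemma 4.2.** *Let $G$ be a Gray counter of dimension $m$ and height $h$ with a leaf at depth $s\ge2$. For every $r\ge4$ there is a Gray counter of dimension $m+r$ and height at most $h+s+r$ that reads at most $35/8+6(m-2)2^{-r}$ bits on average.*

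*Proof.* Write a state of $G$ as $(z,x)$, where $z$ consists of the $s$ bits read on the way to the leaf. The leaf sends $(z_0,x)$ to $(z_1,x)$ for every $x$, where $z_0$ and $z_1$ differ in one bit. Deleting these steps cuts the cycle of $G$ into paths from $(z_1,x)$ to $(z_0,\Pi(x))$. The permutation $\Pi$ is a single cycle because $G$ is.

Add $r$ bits that follow the tour of Lemma 4.1. In the first diamond, run the move $\nu$ that advances the other $s-1$ bits of $z$ along the BRGC, coloured by the parity of $z$. In the second diamond use the following paths.

- From $(p,z_1,x)$ go to $(p_1,z_1,x)$, follow $G$ to $(p_1,z_0,\Pi(x))$, and go to $(q,z_0,\Pi(x))$.
- From $(p,z_0,x)$ go through $(p_0,z_0,x)$ and $(p_0,z_1,x)$ to $(q,z_1,x)$.
- From any other $(p,z,x)$ go through $(p_0,z,x)$ to $(q,z,x)$.

These paths cover every state of that diamond once. We therefore have a permutation that changes one bit per step.

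One trip around the tour acts on $z$ as $\nu$ followed by the transposition of $z_0$ and $z_1$. The move $\nu$ has two cycles on $Q_s$, one through $z_0$ and one through $z_1$, so this action is a single cycle. Consequently $2^s$ trips restore $z$ and apply $\Pi$ to $x$ exactly once. The whole permutation is thus a single cycle.

The bits $(z,x)$ are read only at open strings. There we read $z$ and possibly follow the tree of $G$, which takes at most $\min(m,s+h)$ reads. Adding $6m\cdot2^{-r}$ to the average in Lemma 4.1 gives the claim. ∎

**Theorem 4.3.** *For every $d\ge6$ there is a Gray counter of dimension $d$ that reads at most $35/8$ bits on average.*

*Proof.* Apply Lemma 4.2 to the BRGC with $m=s=2$, taking $r=d-2$. ∎

### 4.2 Tables and their products

For the worst case, Lemma 3.2 asks for an odd move that reads about half of the bits. We will obtain it from a permutation of three symbols that depends on the input.

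A *table* on a finite set is a triple of functions $\alpha,\beta,\gamma$ into $\{1,2,3\}$ that take three different values at every point. Its nine *entries* are
$$a_i=\alpha^{-1}(i),\qquad b_i=\beta^{-1}(i),\qquad c_i=\gamma^{-1}(i).$$
Each *row* (fixed letter) and each *column* (fixed index) partitions the set. The six possible values of $(\alpha,\beta)$ define six *cells*, and each entry is a union of two cells. We call $a_1,b_3,c_2$, which contain the cell $(1,3)$, the *main* entries.

Given tables on several sets, which we call *factors*, we define their *product* on the Cartesian product by two scans from left to right.

- To compute $\hat\alpha$, evaluate $\alpha$ on successive factors until a value other than 1 appears. If none appears, return 1. If it is 3, return 3. If it is 2, evaluate $\beta$ on the later factors. Return 3 as soon as some value differs from 3, and return 2 if none does.
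- To compute $\hat\beta$, do the same with $\alpha,\beta$ exchanged and the values $1,3$ exchanged.

The value $\hat\gamma$ is the remaining symbol. This is the Demazure product on $S_3$ (see [11]), but we use none of its theory.

We write $A_i,B_i,C_i$ for the entries of the product. Juxtaposition denotes Cartesian product and $+$ denotes disjoint union. A star repeats an entry any number of times, and we take the union over all ways of filling the factors. A final capital letter refers to the product of all remaining factors. The empty product is one point, lying in the cell $(1,3)$.

**Lemma 4.4.** *The product is a table, and the following hold with all unions disjoint:*
$$C_1=b_3^*c_1a_1^*,\qquad C_3=a_1^*c_3b_3^*,\tag{1}$$
$$C_2=c_2^*+c_2^*\,(a_2B_1+b_1B_2+b_2A_3+a_3A_2),\tag{2}$$
$$C_2=c_2^*+c_2^*\,(c_1B_1+c_3A_3+a_3C_1+b_1C_3).\tag{3}$$

*Proof.* We use induction on the number of factors. Unprimed capitals refer to the factors after the first, and primed capitals to all factors.

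Let $(i,j)$ be the value of $(\hat\alpha,\hat\beta)$ on the factors after the first. Put $i^\circ=2$ if $j=3$, and $i^\circ=3$ otherwise. Put $j^\circ=2$ if $i=1$, and $j^\circ=1$ otherwise. The two scans give the following.

| Cell of first factor | Entries containing it | New value | Fibre of $C_1'$ | Fibre of $C_2'$ | Fibre of $C_3'$ |
|---|---|---|---|---|---|
| $(1,3)$ | $a_1,b_3,c_2$ | $(i,j)$ | $C_1$ | $C_2$ | $C_3$ |
| $(2,3)$ | $a_2,b_3,c_1$ | $(i^\circ,j)$ | $B_2+B_3$ | $B_1$ | $\emptyset$ |
| $(1,2)$ | $a_1,b_2,c_3$ | $(i,j^\circ)$ | $\emptyset$ | $A_3$ | $A_1+A_2$ |
| $(2,1)$ | $a_2,b_1,c_3$ | $(i^\circ,1)$ | $\emptyset$ | $B_1+B_2$ | $B_3$ |
| $(3,2)$ | $a_3,b_2,c_1$ | $(3,j^\circ)$ | $A_1$ | $A_2+A_3$ | $\emptyset$ |
| $(3,1)$ | $a_3,b_1,c_2$ | $(3,1)$ | $\emptyset$ | everything | $\emptyset$ |

The two new values always differ, so the product is a table. Since rows and columns are partitions, each of the six lines agrees with
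$$C_1'=b_3C_1+c_1A_1,\qquad C_3'=a_1C_3+c_3B_3,$$
$$C_2'=c_2C_2+a_2B_1+b_1B_2+b_2A_3+a_3A_2,$$
$$C_2'=c_2C_2+c_1B_1+c_3A_3+a_3C_1+b_1C_3.$$
Unrolling these recurrences proves (1)–(3). ∎

Write $\mathbf 1$ for a whole factor. A *box* is a Cartesian product that has a main entry or $\mathbf 1$ in each position, except for at most three positions, which may hold any entries.

The scans decompose each $A_i$ and $B_i$ into boxes. For example,
$$A_1=a_1^*,\qquad A_2=a_1^*a_2b_3^*,\qquad A_3=a_1^*a_3\mathbf 1^*+a_1^*a_2b_3^*(b_1+b_2)\mathbf 1^* .$$
Together with (1) and either (2) or (3), this decomposes every entry of a product of $k$ tables into $O(k^3)$ disjoint boxes. These decompositions are valid for all tables.

### 4.3 Composite table construction

Let $n$ be large and even, and put $k=\lceil(n/2)^{1/3}\rceil$. All implied constants below are absolute.

The *excess* of a decision tree on $Q_m$ is its height minus $m/2$. Running trees on disjoint sets of bits, one after another, gives at most the sum of their excesses. A tree is *shallow* if its excess is $O(k)$, and a set is shallow if a shallow tree decides membership in it.

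We work with formal integer combinations of symbols $[B]$, one symbol for each subset $B$ of a cube. A *split* is an expression
$$[B\cup B']-[B]-[B'],$$
where $B,B'$ are disjoint and a single shallow tree determines whether its input lies in $B$, in $B'$, or in neither. A combination is *derivable* if it is a sum of $k^{O(1)}$ splits and negated splits. We will use the following observation, obtained by joining the sets one at a time.

> $(\dagger)$ If a shallow tree determines which of $k^{O(1)}$ disjoint sets $F_i$, if any, contains its input, then $[\bigcup_i F_i]-\sum_i[F_i]$ is derivable.

A table on a cube $X$ is *good* if it has these three properties.

1. Each of $\alpha$, $\beta$, and membership in $c_2$ has a tree of excess at most 1.
2. Each entry $f$ is given as a disjoint union of at most three shallow *parts*, and each main entry has one part. We write $\langle f\rangle$ for the sum of the symbols of the parts.
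3. For each row or column $f,f',f''$, the combination $[X]-\langle f\rangle-\langle f'\rangle-\langle f''\rangle$ is derivable.

The parts of a box $F$ are the products of the parts of its entries, with $\mathbf 1$ counted as one part. We write $\langle F\rangle$ for the sum of their symbols.

**Lemma 4.5.** *Take a row or column of a product of $k$ good tables, on the cube $X$, and decompose its entries into boxes $F_1,F_2,\dots$ as in Section 4.2. Then $[X]-\sum_i\langle F_i\rangle$ is derivable.*

*Proof.* Multiply a split on one factor by fixed sets on the other factors. Suppose these are main entries or $\mathbf 1$, apart from at most two shallow sets. The result is a split on $X$, because the excesses add up to $O(k)$.

Therefore, modulo derivable combinations, we may make these substitutions in a box:
$$b_2=\mathbf 1-a_2-c_2,\qquad a_3=\mathbf 1-a_1-a_2,\qquad b_1=\mathbf 1-b_2-b_3,$$
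$$c_1=\mathbf 1-a_1-b_1,\qquad c_3=\mathbf 1-a_3-b_3 .$$
A bounded number of substitutions per box turns $[X]-\sum_i\langle F_i\rangle$ into $\sum_F\lambda_F\langle F\rangle$, where each $F$ is a word in $\mathbf 1,a_1,a_2,b_3,c_2$.

Now replace every factor by the six-point table with one point in each cell. The $F_i$ still form a partition, and the substitutions are identities between indicator functions. So the combination of indicator functions with coefficients $\lambda_F$ is zero.

On the six-point table, the indicators of $\mathbf 1,a_1,a_2,b_3,c_2$ are linearly independent: evaluate them in turn at $(3,2),(1,2),(2,1),(2,3),(3,1)$. Their products are then independent too, and every $\lambda_F$ is zero. ∎

We apply the product twice, changing the main entries in between. The first product has excess at most 1 on the entries that the second product repeats. The excesses of the two levels therefore add instead of multiplying.

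**Lemma 4.6.** *There are a table on $Q_n$ and a partition of $Q_n$ into $O(k)$ shallow sets $P_j$ such that:*

1. *$\alpha$ and $\beta$ have shallow trees, and $\gamma$ is constant on each $P_j$;*
2. *$[Q_n]-\sum_j[P_j]$ is derivable;*
3. *all six cells have odd size.*

*Proof.* Since $k^2\le n/2\le k^3$, we can divide the bits into $k$ groups of $k$ blocks, each block having $2w$ bits for some $1\le w\le k$. The value of $w$ may vary between blocks.

**Blocks.** Name the bits of a block $u_1,v_1,\dots,u_w,v_w$ in this order. Write down the letter of each bit that equals 1, and collapse each run of equal letters to one letter. The resulting word defines the table.

| Word | empty | $u$ | $v$ | $uv$ | $vu$ | longer |
|---|---|---|---|---|---|---|
| $\alpha$ | 1 | 1 | 3 | 2 | 3 | 2 |
| $\beta$ | 2 | 3 | 2 | 3 | 1 | 1 |
| $\gamma$ | 3 | 2 | 1 | 1 | 2 | 3 |

We use four trees. Each scans one letter until it meets a 1, at index $i$ say, and then reads a range of the other letter.

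| Scan | No 1 met | Then read | A 1 in the range | No 1 in the range | Reads at most |
|---|---|---|---|---|---|
| $v_w,v_{w-1},\dots$ | $a_1$ | $u_1,\dots,u_i$ | $a_2$ | $a_3$ | $w+1$ |
| $u_w,u_{w-1},\dots$ | $b_2$ | $v_1,\dots,v_{i-1}$ | $b_1$ | $b_3$ | $w$ |
| $v_1,v_2,\dots$ | $a_1$ | $u_{i+1},\dots,u_w$ | $b_1$ | $c_1$ | $w$ |
| $u_1,u_2,\dots$ | $b_2$ | $v_i,\dots,v_w$ | $a_2$ | $c_2$ | $w+1$ |

The first tree reads only $w$ bits on inputs in $a_1$. Reading an entire block has excess $w\le k$. So, by $(\dagger)$, the table is good with one part per entry.

**Groups.** Take the product of the $k$ blocks of a group. The scan for $\hat\alpha$ or $\hat\beta$ receives at most one answer $\alpha\ne1$. Every other evaluation reads at most half of a block. Both scans therefore have excess at most 1, and they identify the box containing the input.

To decide $C_1=b_3^*c_1a_1^*$, apply the third tree to the blocks from right to left until a block lies outside $a_1$. That block must lie in $c_1$, and the blocks to its left are tested for $b_3$. This has excess at most 0 and identifies the box.

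Using (3), divide $C_2$ into the three parts
$$c_2^*+c_2^*(c_1B_1+c_3A_3),\qquad c_2^*a_3b_3^*c_1a_1^*,\qquad c_2^*b_1a_1^*c_3b_3^* .$$
All other entries have one part. Decide the first part of $C_2$ from left to right. Decide the other two parts, and $C_3=a_1^*c_3b_3^*$, from right to left.

In these directions, each starred entry is disjoint from the entry met after it. So we test the starred entry block by block, read in full the block where the test fails, and continue with the rest of the expression. At most two blocks are read in full, and every other block contributes excess at most 1. These trees are shallow and identify the box. By $(\dagger)$ and Lemma 4.5, all row and column relations are derivable.

Now exchange the values 1 and 2 in all three functions. The main entries become $A_2,B_3,C_1$, and the resulting *group table* is good.

Its cell $(1,3)$ is $A_2\cap B_3=B_3\setminus(A_1\cap B_3)$. In each block, $|b_3|$ is even because its tree always leaves a bit unread, and $|a_1\cap b_3|=2^w-1$ is odd. Hence $|B_3|$ is even, $|A_1\cap B_3|$ is odd, and this cell has odd size.

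**The whole string.** Take the product of the $k$ group tables. Its two scans have excess at most $k$. Let the $P_j$ be the parts of the $2k$ boxes in (1), together with the $4k+1$ terms of (2), in which the final capital letters are not expanded.

The sets from (1) are shallow by goodness. Each term of (2) is decided by applying at most one of the trees for $c_2,\alpha,\beta$ to each group. This has excess at most $k$ and identifies the box, and each of these boxes has one part. Property 1 follows. Property 2 follows from $(\dagger)$ and Lemma 4.5 applied to the row $C_1,C_2,C_3$.

For large $n$, a shallow tree on $Q_n$ has height less than $n$, so shallow sets have even size. Thus every entry has even size, and two cells in a common entry have equal parity. The entries connect all six cells. The cell $(1,3)$ is the product of the cells $(1,3)$ of the groups, so its size is odd. This proves property 3. ∎

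### 4.4 An odd move

**Lemma 4.7.** *For every large even $n$ there are $K=O(n^{1/3})$ and a move on $Q_K\times Q_n$ of height $n/2+O(n^{1/3})$ that is an odd permutation and never changes the last $n$ bits.*

*Proof.* A *network* is a directed multigraph whose arcs are labelled by shallow subsets of $Q_n$. An arc is *active* for $x$ if its label contains $x$. We impose two conditions.

- For each $x$, every node has either no active arcs, or exactly one active incoming arc and one active outgoing arc.
- Each node has a shallow tree that finds its active outgoing arc or reports that there is none.

Following the active arcs, and fixing the other nodes, gives a permutation $\rho_x$ of the nodes. The *sign* of the network is $\prod_x\operatorname{sgn}\rho_x$.

**A network of sign $-1$.** By Lemma 4.6, write $[Q_n]-\sum_j[P_j]$ as a signed sum of $k^{O(1)}$ splits. Create the following nodes.

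- For each positive split, a node with input $B\cup B'$ and outputs $B,B'$.
- For each negated split, a node with inputs $B,B'$ and output $B\cup B'$.
- A node named 3, with inputs $P_j$ and output $Q_n$.
- Two isolated nodes named 1 and 2.

The formal identity says that each set occurs equally often as an input and as an output. Joining outputs to inputs with the same label gives a network.

We obtain a second network from it. Redirect each arc into node 3, labelled $P_j$ say, to the node $\gamma(P_j)$. For $i=1,2,3$, add an arc from 1 to $i$ labelled $a_i$ and an arc from 2 to $i$ labelled $b_i$.

The permutations of this network are $\sigma_x\circ\rho_x$, where $\sigma_x$ sends $1,2,3$ to $\alpha(x),\beta(x),\gamma(x)$. Exactly three cells give an odd $\sigma_x$, and each has odd size. So the two networks have opposite signs. Keep the one of sign $-1$. It has $k^{O(1)}$ nodes and arcs, and maximum degree $O(k)$.

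**Placing it in a cube.** Delete all loops, which changes no $\rho_x$. Greedily divide the arcs into $O(k)$ classes so that arcs with a common endpoint lie in different classes.

We use $K=O(k)$ bits, consisting of a node field, an arc field, a flag, and one bit per class. A node is represented by its name in the node field, with all other bits zero. An arc $e$ from $v$ to $v'$ becomes the following path, which changes one bit at a time.

1. Set the class bit of $e$, write the name of $e$ in the arc field, and set the flag.
2. Change the node field from $v$ to $v'$ along a shortest path.
3. Clear the flag, then the arc field, then the class bit.

These paths are simple, and their interior strings have a class bit set. An interior string with the flag set identifies $e$ by its arc field. One with the flag clear identifies $e$ by its class and an endpoint. So the paths are internally disjoint and form a subdivision of the network.

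Inserting a node into an arc changes $\operatorname{sgn}\rho_x$ exactly when $x$ lies in the label. Labels have even size, so the subdivided network also has sign $-1$.

Treat unused strings of $Q_K$ as isolated nodes, and put $\pi(z,x)=(\rho_x(z),x)$. This permutation is odd. Coloured by the parity of $z$, it is a move. To compute it, we read $z$ and then follow one shallow tree. ∎

### 4.5 Reading about half of the bits in the worst case

**Theorem 4.8.** *For every sufficiently large $d$ there is a DAT that generates a cyclic Gray code of dimension $d$ and length $2^d$, writing one bit per step. It reads at most $35/8+o(1)$ bits on average and at most $d/2+O(d^{1/3})$ bits in the worst case.*

*Proof.* Let $n$ be large and even. Lemmas 4.7 and 3.2 give a single cycle on $n+O(n^{1/3})$ bits as a composition of $2^{O(n^{1/3})}$ moves of height $n/2+O(n^{1/3})$. Lemma 3.1 turns it into a Gray counter of dimension $m$, where $n\le m\le n+Cn^{1/3}$ for an absolute constant $C$. This counter has height $n/2+O(n^{1/3})$ and a leaf at a depth $s$ with $4\le s=O(n^{1/3})$.

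Given $d$, take the largest even $n\le d-(C+1)d^{1/3}$. Then $r=d-m$ satisfies $d^{1/3}\le r=O(d^{1/3})$. Lemma 4.2 gives a Gray counter of dimension $d$ and height $d/2+O(d^{1/3})$. Its average is at most $35/8+6d\cdot2^{-d^{1/3}}$. ∎

**Corollary 4.9.** *For every constant $c\ge2$ and every sufficiently large $d$, there is a counter of dimension $d$ that writes at most $c$ bits per step. It reads at most $2+2^{2-c}+o(1)$ bits on average and at most $d/2+O(d^{1/3})$ bits in the worst case.*

*Proof.* We first build, for each $r\ge1$, a counter of dimension $r$ that writes at most two bits. It will have two *marked* strings, at which it reads all $r$ bits and writes only one.

For $r=1$, mark both strings. To add a bit, read it at both marked strings and flip it at the first. The two extensions of the second become the new marked strings. This adds $2\cdot2^{-r}$ to the average, which therefore stays below 3.

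Take $r=\lceil\log d\rceil$. Append the Gray counter of dimension $d-r$ from Theorem 4.8, and advance it at one marked string. The result is a counter that writes at most two bits and reads at most $3+o(1)$ on average. This proves the case $c=2$.

To pass from $c$ to $c+1$, add a bit that flips in every step, and advance the other bits only when it equals 1. The worst case grows by one, and an average of $A$ becomes $1+A/2$. ∎

## 5 Conclusion

### 5.1 Summary

A Gray code can visit all $2^d$ strings while reading $O(1)$ bits on average and $(1/2+o(1))d$ bits in the worst case. Neither the order of the average nor the coefficient $1/2$ can be improved, even with unlimited writes. With $c\ge2$ writes, the optimal average lies between $2+2^{1-c}$ and $2+2^{2-c}$, up to $o(1)$ terms.

### 5.2 Future work

Two gaps remain. The optimal average for Gray counters lies between $3$ and $35/8$, and we have not determined it. We also have no lower bound matching the term $O(d^{1/3})$. Can a counter read only $d/2+O(\log d)$ bits in the worst case, and can it do so while writing a single bit?
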